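# Schubert shenanigans: Stanley's constant and a limit shape via branched potentials

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the exponential growth rate of the largest principal specialization of a Schubert polynomial, which Stanley asked for in 2017. The answer is expressed through a linear integral equation with a Bessel kernel and a linear boundary value problem in the plane. The same data give the limit shape of uniformly random reduced bumpless pipe dreams, whose density jumps across the southeast arctic curve. We deduce that this curve bounds the limiting permuton of any sequence of near-maximizing permutations, and carries a singular component of it.

## 1. Introduction

### 1.1. From Algebra to Potential Theory

Let $\Upsilon_w=\mathfrak S_w(1,\dots,1)$ be the principal specialization of a Schubert polynomial. Stanley [Sta] asked whether
$$n^{-2}\log_2\max_{w\in S_n}\Upsilon_w$$
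converges, what the limit is, and what the maximizers look like.

Morales, Pak and Panova [MPP] obtained the lower bound $0.2932$ from layered permutations. Morales, Panova, Petrov and Yeliussizov [MPPY] solved the analogous problem for $\beta=1$ Grothendieck polynomials, found a limiting permuton with a singular curve, and noted the upper bound $0.3774\ldots$ in the Schubert case. The difficulty in that case is the nonlocal rule that two pipes cross at most once. Anderson, Panova and Petrov [APP] simulated the Schubert model and conjectured that it has a limit shape with arctic curves and a limiting permuton. Setiabrata [Set] proved that Stanley's limit exists, leaving its value open.

Here we find the value and the limit shape. The key is that the nonlocal rule can be enforced by local conservation laws, one for each point on the wall of a cylinder in $\mathbb R^3$.

### 1.2. Bumpless pipe dreams

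A *bumpless pipe dream* of order $n$ is a six-vertex configuration on the $n\times n$ grid. Each edge carries a pipe or is a *hole*. Pipes move north and east, entering through all bottom edges and leaving through all right edges. The six tiles are empty, horizontal, vertical, two elbows, and a cross.

The configuration is *reduced* if no two pipes cross twice. The entry columns and exit rows then form a permutation $w$, and $\Upsilon_w$ counts the reduced configurations with this permutation [LLS]. Put $Z_n=\sum_w\Upsilon_w$, so that $Z_n/n!\le\max_w\Upsilon_w\le Z_n$.

The *height function* $h_D$ lives on faces. It vanishes at the northwest corner, increases by one when we step right or down across a hole, and does not change across a pipe. We use coordinates $(x,y)\in[0,1]^2$, with $y$ increasing downward. Rescaled height functions belong to the set $\mathcal H$ of functions with gradient in $[0,1]^2$ and boundary values $\min(x+y,1)$.

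### 1.3. Two linear problems

Let $I_0,K_0$ be the modified Bessel functions, and set
$$\Theta(u)=\frac2\pi\int_0^\infty\frac{K_0(2k)}{I_0(2k)}\,\frac{\sin ku}{k}\,dk,\qquad|\operatorname{Im}u|<4.$$
Let $b=b_1+ib_2$ lie in the strip $\mathbb S=\{0<b_2<2\}$. Join $\bar b$ to $b$ by a path $\gamma$ in $|\operatorname{Im}t|<2$ that meets $\mathbb R$ once, at a negative point. The equation
$$\varrho(u)=-\frac1u-\Theta'(u)+\int_\gamma\Theta'(u-t)\varrho(t)\frac{dt}{2\pi i}\tag{1.1}$$
has a unique solution. Define
$$\begin{gathered}\eta=\int_\gamma\varrho(t)\frac{dt}{2\pi i},\qquad H=\operatorname{Re}\Big[-\log b-\Theta(b)+\int_\gamma\Theta(b-t)\varrho(t)\frac{dt}{2\pi i}\Big],\\ \lambda=H+\int_\gamma\log(1-t)\varrho(t)\frac{dt}{2\pi i}.\end{gathered}\tag{1.2}$$
Put $\eta'(b)=\eta(1-\bar b)$, $V(b)=H(1-\bar b)$ and $F=\lambda+V\eta$. Let
$$\mathcal D=\{b\in\mathbb S:F>0\},\qquad\mathcal C=\{b\in\mathbb S:F=0\}.$$

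We will see that $\mathcal C$ is a smooth curve, that $(\eta,\eta')$ are local coordinates on $\mathbb S$, and that
$$\partial_{b_1}H=\varkappa\,\partial_{b_2}\eta,\qquad\partial_{b_2}H=-\varkappa\,\partial_{b_1}\eta\tag{1.3}$$
for a positive function $\varkappa=\varkappa(b_2)$. Given a function $\Phi(b)$, define $x(b),y(b)$ by $\nabla\Phi+x\nabla\eta+y\nabla\eta'=0$. The second linear problem is
$$\begin{gathered}\operatorname{div}(\varkappa\nabla\Phi)=0\ \text{ in }\mathcal D,\qquad\Phi+x\eta+y\eta'=1\ \text{ on }\mathcal C,\\ \Phi\to0\ \text{ as }b_2\to0\text{ or }b\to\infty.\end{gathered}\tag{1.4}$$

### 1.4. Main results

**Theorem 1.1.** *Problem (1.4) has a unique classical solution, and*
$$\lim_{n\to\infty}\frac1{n^2}\log_2\max_{w\in S_n}\Upsilon_w=\frac{\mathsf c}{\log 2},\qquad\mathsf c=\iint_{\mathcal D}(\lambda-H\eta')\,|dx\wedge dy|.$$

**Theorem 1.2.**

1. *The map $b\mapsto(x,y)$ is a diffeomorphism from $\mathcal D$ onto a domain $\mathcal L\subset(0,1)^2$. There is a function $\mathsf h\in\mathcal H$ such that $\mathsf h=\Phi+x\eta+y\eta'$ and $\nabla\mathsf h=(\eta,\eta')$ on $\mathcal L$. Outside $\mathcal L$ it equals one of $x+y,\ x,\ y,\ 1$.*
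2. *The region $E=\{\mathsf h=1\}$ has positive area. Its boundary in the open square is a strictly decreasing $C^1$ curve $\Gamma$ containing no segment. The gradient of $\mathsf h$ jumps across $\Gamma$ and is continuous elsewhere in the open square.*
3. *For each $\delta>0$, the probability that the rescaled height function of a uniformly random reduced bumpless pipe dream differs from $\mathsf h$ by more than $\delta$ is at most $e^{-c(\delta)n^2}$ for large $n$, with $c(\delta)>0$.*

**Theorem 1.3.** *Let $w_n\in S_n$ satisfy $\log\Upsilon_{w_n}=\mathsf cn^2-o(n^2)$, and let $\mu$ be a limiting permuton of a subsequence. Then $\mu$ has no mass in the interior of $E$, and every arc $I\subset\Gamma$ satisfies $\mu(I)\ge\int_I\eta\,dx>0$.*

The hypothesis holds for the maximizers, and with high probability when $w_n$ is sampled with weight $\Upsilon_w$. Since $\Gamma$ contains no segment, layered permutations are not asymptotically optimal.

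### 1.5. Related work

We borrow several ideas.

- The algebraic input is Lam's theory of the affine nilCoxeter algebra [Lam]. The positive solutions of the recurrence (3.2) are minors of the totally nonnegative Toeplitz matrices studied by Rietsch [Rie].
- Branched potentials go back to Sommerfeld [Som]. Linearizing a Toda-type equation by axisymmetric harmonic functions goes back to Ward [War].
- Equation (1.1) has the form of Lieb's equation for the six-vertex model. The identity (3.1) is of Sutherland's type.
- We follow the variational framework of [CKP] and the tangent plane method of [KP]. Phase coexistence occurs in the five-vertex model [dGKW], and conservation laws for limit shapes appear in [RS].
- Lemma 5.1, the use of Rademacher's theorem, and the deletion of a few redundant crosses are adapted from [Set].

### 1.6. Outline

Section 2 interprets (1.2) in terms of Brownian motion. Section 3 shows that $\lambda$ is the free energy of a transfer matrix. Section 4 solves the resulting variational problem, and Section 5 shows that it governs reduced pipe dreams. Section 6 proves Theorem 1.3.

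We use one classical fact repeatedly [AIM]. Consider a nonconstant solution of a planar elliptic Beltrami system with smooth coefficients, or the nonconstant gradient of a solution of a planar elliptic equation without lower order terms. Such a map is open and discrete, and its local degree has constant sign. The local degree is $\pm1$ exactly where the Jacobian is nonzero. Hence the argument principle and Hurwitz's theorem apply to it.

## 2. Potentials on a branched space

### 2.1. The spaces

A *state* is a pair $p>0$, $q\in\mathbb R$. Map the upper half-plane $\Sigma$ by
$$z=X+iY=p\zeta+q+\frac2\pi\log\frac{\zeta-1}{\zeta+1}.$$
The *axes* $\mathsf A=(-\infty,-1)$ and $\mathsf A'=(1,\infty)$ are each mapped increasingly onto $\mathbb R$. On the *wall* $(-1,1)$ we have $Y=2$. The zeros of $dz/d\zeta$ are $\pm\sqrt{1-4/(\pi p)}$, and the Schwarz–Christoffel formula identifies $\Sigma$ as follows.

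- **Type I** ($p<4/\pi$). A half-plane and the strip $\mathbb S$ are glued crosswise along the segment from $b_1$ to $b$. Here $b$ is the critical value of $z$, and $(p,q)\mapsto b$ is a bijection onto $\mathbb S$.
- **Type II** ($p\ge4/\pi$). A rectangle $[q-\xi,q+\xi]\times[0,2]$ is removed from the half-plane. The half-strip $\mathbb S\cap\{X>q-\xi\}$ is attached to its left side, and $\mathbb S\cap\{X<q+\xi\}$ to its right side. Here $\xi\to\infty$ as $p\to\infty$.

Rotating about the axes gives a flat three-dimensional space with cylindrical ends at $\zeta=\pm1$ and a Euclidean end at $\zeta=\infty$. We call $g$ *harmonic* if $\operatorname{div}(Y\nabla g)=0$. This equation has the same form in the coordinate $\zeta$, where its coefficient is smooth. We call $g$ *regular* on an axis if it is locally bounded there.

### 2.2. The potentials

Let $o\in\mathsf A$ and $o''\in\mathsf A'$ be the points with $z=0$, and let $o'\in\mathsf A'$ be the point with $z=1$. Put $L_\pm=\log\frac{|z|\pm X}2$, so that $L_++L_-=2\log(Y/2)$. The following harmonic functions vanish on the wall.

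- $P$ is the probability that Brownian motion escapes through the Euclidean end without hitting the wall. Put $\eta=P(o)$.
- $G$ is the Green's function with pole $1/|z|$ at $o$. By Green's formula, $G\sim\eta/|z|$ at $\infty$.
- $U$ is regular on $\mathsf A'$, and $U-2\log Y$ is regular on $\mathsf A$. These two functions are bounded in the respective cylindrical ends, and $U=L_++o(1)$ at $\infty$.

These functions are unique by the maximum principle. They converge exponentially in the cylindrical ends and have multipole expansions at $\infty$. They also depend analytically on the state. Indeed, nearby spaces can be identified isometrically near the axes and the ends, so the operator varies only on a compact set, and does so analytically.

Define $\chi$ and $W$ by
$$d\chi=Y(G_Y\,dX-G_X\,dY),\qquad dW=G\,dX+\chi\,\frac{dY}Y,$$
with $\chi=0$ on $\mathsf A'$ and $W\to0$ at $\zeta=1$. Then $W$ is harmonic and vanishes on the wall. On $\mathsf A'$ it equals $W(u)=\int_{-\infty}^uG\,dX$.

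On $\mathsf A$ we have $\chi=2\eta$ to the left of $o$ and $\chi=2\eta-2$ to the right of $o$, and $W$ has the singularity $\chi\log Y$. On the wall, $-\chi/2$ is the harmonic measure, seen from $o$, of the arc joining the given point to $\zeta=1$. Define $H$ and $\lambda$ by
$$W=\eta L_++H+o(1)\ \text{ at }\infty,\qquad\lambda=W(o').$$

The reflection $\zeta\mapsto-\bar\zeta$, $z\mapsto1-\bar z$ sends $(p,q)$ to $(p,1-q)$ and exchanges $o$ and $o'$. Primes denote mirror images, and $V$ is the mirror image of $H$. Thus $\eta'=P(o')$ and $U'=2\log(Y/2)-U$. Green's formula for $G'$ and $U$ gives
$$U(o')=\lim_{R\to\infty}\Big(\eta'\log R-\int_{-R}^\infty G'|_{\mathsf A}\,dX\Big)=-V,\qquad\text{and likewise}\quad U'(o)=-H.\tag{2.1}$$

**Lemma 2.1.** *Equation (1.1) is uniquely solvable, and for type I states $\eta,H,\lambda$ are given by (1.2).*

*Proof.* Let $\langle g\rangle=\frac1\pi\int_0^\pi g(X+iY\cos\phi)\,d\phi$ be the harmonic function with values $g$ on the axis. Let $r_t=\sqrt{(X-t)^2+Y^2}$. Since $r_0^{-1}=\frac2\pi\int_0^\infty K_0(kY)\cos kX\,dk$, the function $r_t^{-1}-\langle\Theta'(\cdot-t)\rangle$ vanishes at $Y=2$ whenever $|\operatorname{Im}t|<2$.

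Suppose $b_1<0$, take $\gamma$ vertical, and let $\varrho$ solve (1.1). The function $C=\int_\gamma\varrho(t)r_t^{-1}\frac{dt}{2\pi i}$ is bounded, and harmonic off the gluing segment. On the axis it is $\pm$ a Cauchy integral. By the Plemelj formula, it continues through the segment, from either side, to $\langle\varrho\rangle-C$.

Take $C$ on the half-plane and $\langle\varrho\rangle-C$ on the strip. By (1.1), this function has the pole $1/|z|$ at $o$ and vanishes on the wall. So it is $G$.

A solution of the homogeneous equation would give the zero function in the same way, and so it vanishes. The homogeneous equation depends only on $b_2$. The Fredholm alternative therefore gives unique solvability for all $b$.

The behavior of $C$ at $\infty$ gives the formula for $\eta$. Integrating $G$ along $\mathsf A'$ gives the formula for $\lambda-H$, and
$$H=\lim_{R\to\infty}\Big(\operatorname{Re}\int_{-R}^b\varrho(u)\,du-\eta\log R\Big).$$
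Substitute (1.1) and use $\Theta(R)=\log R+o(1)$ to obtain (1.2). The case $b_1\ge0$ follows by analytic continuation. ∎

The function $\varrho+1/u$ solves an equation on the vertical segment, whose length is $2b_2$. It follows that $\eta$ and $H$ extend analytically across $\mathbb R\setminus\{0\}$, where $\eta=\mathbf 1_{b_1>0}$. It also follows that, as $b\to0$,
$$H=-\log|b|+O(1),\qquad\eta=1-\tfrac1\pi\arg b+b_2(A+B\arg b),\tag{2.2}$$
with $A,B$ real-analytic. In particular, $|\nabla\eta|\to\infty$ as $b\to0$. The definition of $\eta$ as an escape probability shows that $\eta\to\mathbf 1_{b_1>0}$ as $b\to\infty$.

### 2.3. Varying the state

For type I states we also allow the wall to be deformed to $Y=2e^{t\varphi(X)}$, where $\varphi\in C_c^\infty$ and $t$ is small. The definitions of $G,\chi,W,\eta,H,\lambda$ are unchanged. On the wall put
$$a=1-\eta+\chi/2,\qquad\theta=W-\chi\log(Y/2).$$
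Then $a$ increases from $0$ to $1-\eta$ as $\zeta$ runs from $-1$ to $1$. Moreover, $d\theta=-2\log(Y/2)\,da$, and $\theta=0$ near $a=1-\eta$. For a straight wall, $\theta\equiv0$.

**Lemma 2.2.** *Consider a family of spaces whose wall is straight at $t=0$. Let dots denote derivatives at $t=0$ and fixed $z$. Then*
$$\dot W=\dot HP+\dot\eta U+\mathcal P[\dot\theta],\tag{2.3}$$
*where $\mathcal P[\dot\theta]$ is the bounded harmonic function equal to $\dot\theta$ on the wall and to $0$ at $\infty$.*

*Proof.* In terms of derivatives at fixed $\zeta$,
$$\dot W=\partial_tW-G\,\partial_tX-\chi\,\partial_tY/Y.\tag{2.4}$$
So $\dot W$ is bounded, and hence harmonic, near the critical points of $z$. The two sides of (2.3) have the same singularity on $\mathsf A$, the same behavior at $\infty$, and the same values on the wall. ∎

We record three consequences for straight walls. Evaluating at $o'$ gives
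$$d\lambda=\eta'\,dH-V\,d\eta.\tag{2.5}$$

Next, fix an interval of the wall of a type I state, specified by its $X$-coordinates. Let $\omega,\omega'$ be its harmonic measures from $o,o'$. Apply $Y\partial_Y$ to (2.3) and to its mirror image at the endpoints of the interval. This gives
$$d\omega=\alpha_1\,d\eta+\alpha_2\,dH,\qquad d\omega'=\alpha_1\,d\eta'-\alpha_2\,dV,\tag{2.6}$$
with the same coefficients in both formulas.

Finally, apply $\partial_\zeta$ to (2.4) at a simple critical point of $z$, with critical value $z_*$. Using $\chi_\zeta=iYG_\zeta$, we obtain
$$P_\zeta\,dH+U_\zeta\,d\eta=-G_\zeta\,dz_*,\qquad P_\zeta\,dV-U_\zeta\,d\eta'=G'_\zeta\,dz_*.\tag{2.7}$$

**Lemma 2.3.** *At the branch point of a type I state, $G_\zeta$ and $G'_\zeta$ are linearly independent over $\mathbb R$.*

*Proof.* Otherwise some nontrivial combination $g=c_1G+c_2G'-c_3/|z|$ vanishes there together with its gradient, because $1/|z|$ is critical at the branch point. Then at least four sectors of alternating signs meet at this point.

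By the maximum principle, each nodal domain of $g$ reaches a pole of its own sign, or reaches the wall where $g$ has that sign. In cyclic order, these sources form three groups: the point $o$; the wall together with $o''$; and the point $o'$. Each group has a single sign. Four alternating signs are therefore impossible. ∎

**Lemma 2.4.** *The map $(p,q)\mapsto(\eta,H)$ is a diffeomorphism onto $(0,1)\times\mathbb R$. For fixed $H$, the type II states form an interval $0<\eta\le\eta_H<1$, which is empty if $H\ge0$.*

*Proof.* Suppose $\dot\eta=\dot H=0$. Then $\dot W=0$, and so
$$0=\dot G=\partial_tG-2\operatorname{Re}(G_\zeta\,\partial_tz/z_\zeta).$$
At the critical points of $z$ we have $G_\zeta\ne0$, by Lemma 2.3 or by Hopf's lemma. So the real affine function $\partial_tz=\dot p\zeta+\dot q$ vanishes at both zeros of $z_\zeta$, counted with multiplicity. Thus $\dot p=\dot q=0$, and the map is a local diffeomorphism.

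The function $P$ decreases from $1$ to $0$ along $\mathsf A$. Indeed, a point of $\mathsf A$ where $P>c$ is joined to $\infty$ within $\{P>c\}$, and the minimum principle applies in the region cut off by this path. By analyticity the decrease is strict. Hence each level set of $\eta$ is a curve parametrized by $p$, and $H$ is strictly monotone along it. As $p\to0$ along this curve, $b\to0$, so $H\to+\infty$ by (2.2).

For type II states, consider $U'$ in the half $\operatorname{Re}\zeta<0$. It vanishes on the wall and tends to $+\infty$ at $\infty$. By symmetry it equals $\log(Y/2)\ge0$ on the dividing ray $\{X=q,\ Y\ge2\}$. Therefore $H=-U'(o)<0$.

A Brownian path from $o$ reaches the dividing ray with probability at least $\eta$. Before that, it visits $X=q-\xi$, so it arrives at $Y<R$ with probability at most $R/\xi$. Hence $H\to-\infty$ as $p\to\infty$, which proves bijectivity.

The argument used for $P$ shows that $U'$ decreases along $\mathsf A$. So on the line $p=4/\pi$, the value $H$ is a negative decreasing function of $\eta$ that tends to $-\infty$. The type II states are those on or below its graph. ∎

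We now regard $\lambda$ as a function of $(\eta,H)$. By (2.5), $\lambda_\eta=-V$ and $\lambda_H=\eta'$. Consider the quadratic form
$$Q=d\eta\,dV+d\eta'\,dH=-\lambda_{\eta\eta}\,d\eta^2+\lambda_{HH}\,dH^2.$$

**Lemma 2.5.** *For type I states, $Q$ is a nonzero multiple of $|db|^2$, and (1.3) holds with $\varkappa$ smooth and positive on $[0,2)$. For $p>4/\pi$, the form $Q$ has a null direction with $d\eta\ne0$.*

*Proof.* For type I, (2.7) shows that $P_\zeta$ and $U_\zeta$ are independent over $\mathbb R$. Under $\zeta\mapsto-\bar\zeta$, the function $P$ is even and $U-\log(Y/2)$ is odd. So $U_\zeta=i\varkappa P_\zeta$ at the branch point, with $\varkappa\ne0$ real and depending only on $p$.

Thus $dH+i\varkappa\,d\eta$ and $dV-i\varkappa\,d\eta'$ are complex multiples of $db$, which gives (1.3). The imaginary part of the first form times the conjugate of the second is $\varkappa Q$. It is nonzero by Lemma 2.3. At $b=-1$ we have $\partial_{b_1}H=\pi\,\partial_{b_2}\eta=1-\Theta'(1)>0$. So $\varkappa$ is smooth up to $b_2=0$, with $\varkappa(0)=\pi$.

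For $p>4/\pi$, vary the state keeping one critical value fixed. Since $P_\zeta\ne0$ on the wall, (2.7) gives $dH=-r\,d\eta$ and $dV=r\,d\eta'$ for some real $r$. Hence $Q=0$, and $d\eta\ne0$ by Lemma 2.4. ∎

## 3. From pipes to potentials

### 3.1. Rows on a ring

Consider words on $\mathbb Z/N$ with $m$ pipes and $d=N-m$ holes. Pipes carry letters $1,2,\dots$, and the hole $\circ$ is larger than every letter. We allow a cross only when the horizontal pipe has a strictly larger letter than the vertical one. A row of tiles is then a collection of disjoint *jumps*. In a jump, a pipe moves right over holes and smaller letters and lands on a hole.

Let $\mathbf B(u)$ be the operator on words that sums over all rows, with weight $u$ for each empty tile. Let $\mathbf u_i$ exchange the entries at $i,i+1$ if the first is larger, and give zero otherwise. The $\mathbf u_i$ satisfy the affine nilCoxeter relations.

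Given fields $\theta_k$ and $H$, we insert in both operators a factor $e^{\theta_k-H}$ for each step of the letter $k$ to the right, and its inverse for each step to the left. Then $e^{NH}\mathbf B(1)$ gives weight $e^{\theta_k}$ to each horizontal edge with letter $k$, and weight $e^H$ to each horizontal hole.

The operator $\mathbf h_1=\sum_i\mathbf u_i$ is irreducible, since it has the transitions of the multispecies TASEP on a ring. Let $\psi$ be its positive left eigenvector. It is invariant under rotation. We normalize it by $\psi(\mathsf w_0)=1$, where $\mathsf w_0$ is the increasing word.

**Lemma 3.1.** *We have $\psi\mathbf B(u)=R(u)\psi$ for a polynomial $R$. If $\theta_k=0$ and there are at most $J$ different letters, then $|\log\psi|\le C(J,H)N^2$, and $R(u)$ is at most its value for $m$ distinct letters, for every $u>0$.*

*Proof.* Let $\mathbf L$ be the sum of all tiles at one site, and let $\mathbf E$ be the empty tile with weight one. On two adjacent sites,
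$$[\mathbf u,\mathbf L_1\mathbf L_2]=\mathbf L_1\mathbf E_2-\mathbf E_1\mathbf L_2.\tag{3.1}$$
To check this, write inputs as (west; south, south) and outputs as (north, north; east). Both sides send $(\circ;k,\circ)$ and $(k;\circ,\circ)$ to $(k,\circ;\circ)$. Both send $(\circ;\circ,k)$ to $-(\circ,k;\circ)-(\circ,\circ;k)$. Both vanish on the other five patterns of holes. Terms with the same input and output carry the same field factors.

Summing around the ring gives $[\mathbf h_1,\mathbf B(u)]=0$. The Perron eigenvalue of $\mathbf h_1$ is simple, so the first claim follows.

This eigenvalue is at most $Ne^{|H|}$. If $I$ is a set of commuting generators, their product occurs $|I|!$ times in $\mathbf h_1^{|I|}$. So applying this product increases $\log\psi$ by $O(N)$ at most. Up to rotation, any word can be turned into any other by $O_J(N)$ such products: sort it by odd–even sorting, reverse the order of its blocks by boundedly many block exchanges, and unsort. This bounds $\psi$.

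Finally, a sequence of rows remains allowed when equal letters are made distinct. This gives the last claim. ∎

Now let the letters be $1,\dots,m$. We use the following result of Lam [Lam], combined with [LM]. The sums $\mathbf h_j$, $j<N$, of cyclically decreasing products of $j$ generators commute. If all hooks of a partition $\nu$ are shorter than $N$, then its Jacobi–Trudi determinant $\mathbf s_\nu$ in the $\mathbf h_j$ has exactly one Grassmannian term. That term has shape $\nu$ and coefficient one.

All other terms annihilate $\mathsf w_0$, because $\mathsf w_0$ has a single cyclic descent. So for $i+j\le N$, the operator $\mathbf s_\nu$ for an $i\times j$ rectangle moves the last $j$ entries of $\mathsf w_0$ to the right past the first $i$ entries. Let $T_{i,j}$ be its eigenvalue on $\psi$. It is positive for $i\le m$.

Put $\bar\theta=(dH+\sum\theta_k)/N$. The Desnanot–Jacobi identity and rotation invariance give
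$$\begin{gathered}T_{i,j}^2=T_{i+1,j}T_{i-1,j}+T_{i,j+1}T_{i,j-1}\qquad(i,j\ge1,\ i+j<N),\\ T_{0,j}=T_{i,0}=1,\qquad\log T_{i,N-i}=N\sum_{k\le i}(\bar\theta-\theta_k),\qquad\log T_{m,j}=jN(H-\bar\theta).\end{gathered}\tag{3.2}$$
In $\mathsf w_0$ only the pipe $m$ can jump. A jump of length $j$ produces a rotation of the word that defines $T_{m-1,j}$. Comparing the field factors, we get
$$R(u)=\sum_{j=0}^du^{d-j}\,\frac{T_{m-1,j}}{T_{m,j}}.\tag{3.3}$$

### 3.2. Asymptotics

**Proposition 3.2.** *Take any space from Section 2, with straight or deformed wall. Let $d/N\to\eta$ and $\theta_k=\theta(k/N)$, with $\theta$ extended by zero. Then for $u>0$,*
$$N^{-1}\log R(u)\to W(u)-H,$$
*where $u$ is regarded as a point of $\mathsf A'$.*

*Proof.* Put $a^*=1-\eta$ and $\Delta=\{0\le a\le a^*,\ s\ge0,\ a+s\le1\}$. The function $f_N(a,s)=N^{-2}\log T_{Na,Ns}$ solves the finite difference version of
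$$e^{f_{aa}}+e^{f_{ss}}=1.\tag{3.4}$$
We construct a solution of (3.4), show that $f_N$ converges to it, and then control a boundary derivative.

*Step 1. A change of variables.* On $\Sigma$ put
$$a=a^*+\tfrac\chi2-e^{L_-}G,\qquad s=\eta-\tfrac\chi2-e^{L_+}G.$$
With $\sqrt z=v_1+iv_2$, differentiation gives
$$\frac{ds}{v_1}+i\frac{da}{v_2}=\big(-2G-v_1G_{v_1}-v_2G_{v_2}+i(v_1G_{v_2}-v_2G_{v_1})\big)\,d\sqrt z.\tag{3.5}$$
So $(s,a)$ solves a Beltrami system.

The axis $\mathsf A$ is mapped into the lines $s=0$ and $a=0$, and the wall into $a+s=1$. The part $X<0$ of $\mathsf A'$ is mapped into $s=\eta$, starting and ending at the vertex $(a^*,\eta)$. The part $X>0$ is mapped into $a=a^*$. This boundary curve winds once around $\Delta$. By the argument principle, $(a,s)$ is a diffeomorphism from $\Sigma$ onto the interior of $\Delta$ minus a slit along $s=\eta$.

*Step 2. The solution.* Define $f$ by
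$$f_{aa}=L_--\log|z|,\qquad f_{ss}=L_+-\log|z|,\qquad f_{as}=-\log|z|,$$
with $f=f_a=f_s=0$ at $o$. These equations are compatible by (3.5), and (3.4) holds. The asymptotics of $G$ show that $f,f_a,f_s$ are continuous on the closed disc $\overline\Sigma$. Differentiating both sides, we check that
$$f_a-f_s=(a-a^*)L_--(s-\eta)L_+-W+C\tag{3.6}$$
for a constant $C$.

On the sides $a=0$ and $s=0$ we have $f=0$. On the wall, (3.6) reads $f_a-f_s=C-\theta$. On the side $a=a^*$ the derivative $f_s$ is constant, and (3.6) at $\infty$ shows that it equals $H-C$. Comparing the two resulting values of $f(a^*,\eta)$ gives $C=\eta H+\int\theta\,da$. So $f$ has the limiting boundary values prescribed by (3.2).

Along the slit, $f_a$ is constant, so $f$ is continuous across it. Let $X_1<X_2<0$ be the two preimages of a point $(a_0,\eta)$ of the slit. The first lies on the side $s>\eta$. Then
$$f_s(X_2)-f_s(X_1)=\int_{X_1}^{X_2}(a-a_0)\,d\log|X|\ge0.$$
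Hence $f$ is concave in each variable on all of $\Delta$.

*Step 3. Convergence.* By (3.2), $f_N$ is concave in each variable. It also obeys a comparison principle: if $B$ satisfies the discrete equation with $<1$ in place of $=1$, then $f_N-B$ has no interior maximum.

Near a side parallel to an axis, use the barrier
$$\ell+\varepsilon(2-a^2-s^2)+M(t-t^2/2),$$
where $\ell$ is the linear boundary datum and $t$ is the distance to that side. Near a point $p_0$ of the slanted side, use
$$f(p_0)+\varepsilon+M|(a,s)-p_0|^2+M'(t-t^2/2),$$
with $t=1-a-s$ and $M'\gg M$. These barriers bound $f_N$ from above near the boundary, and concavity bounds it from below. So a subsequence converges uniformly to a separately concave function $\hat f$ with the same boundary values as $f$.

By concavity and Jensen's inequality, mollifications of $f$ satisfy (3.4) with $\le1$. Subtracting $\varepsilon(a^2+s^2)$ makes them barriers. Hence $\hat f\le f$.

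Conversely, suppose that $\hat f-f-\varepsilon(a^2+s^2)$ has an interior minimum. Off the slit this contradicts the discrete equation, by the usual argument for monotone schemes [BS]. On the slit, including its tip, we have $f_{aa}=0$, and the minimum contradicts the concavity of $\hat f$ in $a$. So $\hat f=f$.

*Step 4. The boundary derivative.* Put $\phi(s)=-f_a(a^*,s)$. By (3.6),
$$\phi(s)=(s-\eta)\log X+W(X)-H,\qquad s=\eta-XG(X),\qquad X\in\mathsf A',\ X>0.$$
The function $\phi$ is concave and $\phi'=\log X$. So
$$\max_s\,[(\eta-s)\log u+\phi(s)]=W(u)-H.$$
Concavity of $f_N$ in $a$ and Step 3 give $\liminf N^{-1}\log(T_{m-1,Ns}/T_{m,Ns})\ge\phi(s)$. By (3.3), this proves the lower bound.

For the upper bound, put
$$g(s)=W(u)-H+(s-\eta)\log u+\varepsilon(2-s^2),\qquad t=m/N-a.$$
On $0\le t\le t_0$ consider
$$B=(H-\bar\theta)s+t\,g(s)+t^2\log t.$$
For small $t_0$ this is a barrier, since $e^3t^2+e^{-2\varepsilon t}<1$. It dominates $f_N$ on the boundary of this region, as follows.

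- At $t=0$ we have equality.
- At $s=0$ we use $g(0)>\phi(0)=0$.
- On the slanted side, $f_N=(H-\bar\theta)s-Ht$, and $g(\eta)>-H$.
- At $t=t_0$ we use Step 3, the separate concavity of $f$, and $g\ge\phi+\varepsilon$.

Taking $t=1/N$ gives $N^{-1}\log(T_{m-1,j}/T_{m,j})\le g(j/N)$ for all $j$. Now apply (3.3). ∎

In particular, $\lambda(\eta,H)=\lim N^{-1}\log(e^{NH}R(1))$ is the free energy of the ring with zero fields on the pipes.

## 4. The variational problem

### 4.1. Surface tension

As a limit of logarithms of Perron eigenvalues, $\lambda$ is convex in $H$. By Lemmas 2.4 and 2.5, $\lambda(\cdot,H)$ is therefore convex on its type II interval and strictly concave on the rest of $(0,1)$. Moreover, $Q$ is positive definite for type I states.

We have $\lambda\ge H_+=\max(H,0)$, because $W(o')>0$ and $R(1)\ge1$. A row is determined by the endpoints of at most $\min(m,d)$ jumps. Hence $\lambda\to H_+$ as $\eta\to0$ or $\eta\to1$.

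The number $F=\lambda-\eta\lambda_\eta$ is the intercept of a tangent line to $\lambda(\cdot,H)$. Therefore:

- for type II states, $F<0$, with strict inequality by analyticity;
- for type I states, $F>V+H_+$, and also $F>H$ if $H\ge0$.

In particular, by (2.2), $\mathcal D$ contains half-discs around $b=0$ and $b=1$. Define
$$\mathcal F(V,H)=\max_{0\le\eta\le1}(\lambda+V\eta),\qquad\sigma(\eta,\eta')=\inf_{V,H}(\mathcal F-V\eta-H\eta').$$
The function $\sigma$ is concave, continuous and nonnegative on $[0,1]^2$, and it vanishes at the corners. It satisfies
$$\sigma(\eta,\eta')\ge\inf_H\big(\lambda(\eta,H)-H\eta'\big).\tag{4.1}$$

Write $\boldsymbol\eta=(\eta,\eta')$.

**Lemma 4.1.** *The set $\mathcal C$ is a smooth curve, and $\boldsymbol\eta$ is injective on $\mathcal D\cup\mathcal C$. The open square is the disjoint union of the connected set $\boldsymbol\eta(\mathcal D)$ and*
$$\mathcal N=\{t\boldsymbol\eta(b):b\in\mathcal C,\ 0<t\le1\}.$$
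*Each ray from the origin into the square meets $\boldsymbol\eta(\mathcal C)$ once, transversally. We have $\sigma=\lambda-H\eta'$ and $\nabla\sigma=-(V,H)$ on $\boldsymbol\eta(\mathcal D\cup\mathcal C)$. On $\mathcal N$, the function $\sigma$ is homogeneous of degree one.*

*Proof.* The maximum defining $\mathcal F$ can be attained only at $\eta=0$, at $\eta=1$, or at the unique critical point on the concave part. The two endpoints are never both maximizers, since $\lambda>H_+$ in between.

The subdifferential of $\mathcal F$ is the convex hull of the gradients contributed by the maximizers. So it meets the open square only if a type I state is a maximizer. By the inequalities above, it is then either $\{\boldsymbol\eta(b)\}$ with $b\in\mathcal D$, or the segment $[0,\boldsymbol\eta(b)]$ with $b\in\mathcal C$. Every point of the open square is a subgradient somewhere, because $\mathcal F\ge\max(0,V,H,V+H)$.

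We have $dF=\eta\,dV+\eta'\,dH$, and $Q>0$ says that $F$ is locally strictly convex in $(V,H)$. So no point of the open square is a subgradient along a whole segment. This gives injectivity and the formulas for $\sigma$.

Finally, $\max(\eta,\eta')\to1$ as $b_2\to0$ or $b\to\infty$. So $\boldsymbol\eta(\mathbb S)$ avoids a neighborhood of the origin, and every ray meets $\mathcal N$. Transversality follows from $\boldsymbol\eta\cdot\nabla_{\boldsymbol\eta}F=Q(\boldsymbol\eta)>0$. ∎

### 4.2. The maximizer

**Proposition 4.2.** *The functional $\iint\sigma(\nabla g)$ has a unique maximizer $\mathsf h$ in $\mathcal H$, and its maximum is $\mathsf c$. Problem (1.4) is uniquely solvable, and parts 1 and 2 of Theorem 1.2 hold.*

*Proof.* *Step 1. Regularization.* Mollify $\sigma$ to obtain smooth, uniformly concave functions $\sigma_\varepsilon$ on the closed square. Let $\Phi_\varepsilon(\eta,\eta')$ solve
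$$\operatorname{div}\big(\operatorname{cof}(D^2\sigma_\varepsilon)\nabla\Phi_\varepsilon\big)=0,\qquad\Phi_\varepsilon=(1-\eta)(1-\eta')\ \text{ on the boundary}.$$
The matrix $\operatorname{cof}D^2\sigma_\varepsilon$ is divergence free, so affine functions are solutions. Hence
$$\max(0,1-\eta-\eta')\le\Phi_\varepsilon\le\min(1-\eta,1-\eta').\tag{4.2}$$

The solution is $C^1$ on the closed square, since the corners are convex. By (4.2), the map $(x,y)=-\nabla\Phi_\varepsilon$ sends the sides $\eta=1$, $\eta'=1$, $\eta=0$, $\eta'=0$ to the sides $y=0$, $x=0$, $y=1$, $x=1$. So it is a diffeomorphism of the open square.

The Legendre transform $h_\varepsilon=\Phi_\varepsilon+x\eta+y\eta'$ belongs to $\mathcal H$ and solves the Euler–Lagrange equation for $\sigma_\varepsilon$. It is therefore a maximizer for $\sigma_\varepsilon$. Along a subsequence, $\Phi_\varepsilon\to\Phi$ and $h_\varepsilon\to\mathsf h$ uniformly, and $\mathsf h$ is a maximizer for $\sigma$.

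*Step 2. The limiting equation.* The Hessians $D^2\sigma_\varepsilon$ are locally bounded and converge almost everywhere. So $\operatorname{div}(\operatorname{cof}(D^2\sigma)\nabla\Phi)=0$ weakly.

In $\mathcal N$ this equation says that $\Phi$ is affine along rays. Since $\Phi(0)=1$, we get $\Phi-\boldsymbol\eta\cdot\nabla\Phi=1$ there. The conormal vector on $\boldsymbol\eta(\mathcal C)$ is a rotated tangential derivative of $\nabla\sigma$. It is thus the same on both sides, and it is radial. So $\Phi$ satisfies the Robin condition in (1.4) weakly, and is therefore smooth up to $\mathcal C$.

In the coordinate $b$, the operator has principal part proportional to the Laplacian, by Lemma 2.5. It annihilates $1,\eta,\eta'$, as does $\operatorname{div}\varkappa\nabla$. So the two equations coincide. Together with (4.2), this shows that $\Phi$ solves (1.4). For uniqueness, divide the difference of two solutions by $\eta+\eta'$, and apply the maximum principle and Hopf's lemma.

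The function $\Phi$ is not affine on $\boldsymbol\eta(\mathcal D)$. Otherwise it would vanish by (4.2), contradicting the Robin condition. By Hurwitz's theorem, $b\mapsto(x,y)$ is a diffeomorphism onto a domain $\mathcal L$. On $\mathcal L$ we have $\mathsf h=\Phi+x\eta+y\eta'$ and $\nabla\mathsf h=\boldsymbol\eta$.

*Step 3. The liquid region.* Let $\mathcal U=\{\max(x,y)<\mathsf h<\min(x+y,1)\}$. It contains $\mathcal L$. Let $b$ approach the boundary of $\mathcal D$.

- If $b\to\mathcal C$, then $\mathsf h\to1$.
- If $b\to\infty$ or $b\to\mathbb R\setminus\{0,1\}$, then $\Phi\to0$ and $\boldsymbol\eta$ tends to $(1,1)$, $(1,0)$ or $(0,1)$. Accordingly, $\mathsf h-x-y$, $\mathsf h-x$ or $\mathsf h-y$ tends to zero.
- If $b\to0$, then $\nabla_b\Phi$ is bounded by boundary regularity, $\nabla_b\eta'$ is bounded, and $|\nabla_b\eta|\to\infty$. Hence $x\to0$. In the same way, $y\to0$ as $b\to1$.

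So $\mathcal L$ is a component of $\mathcal U$. At one end of $\mathcal C$ we have $\boldsymbol\eta\to(0,1)$, and hence $y\to1$. Therefore $\mathcal L$ meets every row of the open square.

In each row, the contact sets $\{\mathsf h=x+y\}$ and $\{\mathsf h=y\}$ are initial segments, while $\{\mathsf h=x\}$ and $\{\mathsf h=1\}$ are final segments. So each row of $\mathcal U$ is an interval, and $\mathcal L=\mathcal U$. It also follows that the four contact sets are disjoint in the open square. They are bounded by monotone curves. The list above then shows that $\nabla\mathsf h$ is continuous across the boundaries of the first three.

*Step 4. The curve $\Gamma$.* No arc of $\mathcal C$ is mapped to a point. Otherwise $\Phi$ would have affine Cauchy data there and would be affine, by unique continuation. Since $\eta\,dx+\eta'\,dy=0$ along $\mathcal C$, no arc is mapped into a side of the square either. Hence $\Gamma$ is nonempty, and $E$ has positive area.

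Near a point of $\Gamma$, the domain $\mathcal L$ is one side of a monotone curve. So the cluster set of $b$ at this point is a connected subset of $\mathcal C$, and hence a single point. Thus $b$ extends continuously to $\Gamma$, and $\Gamma$ is $C^1$ with slope $-\eta/\eta'$. This slope determines $b\in\mathcal C$, so $\Gamma$ contains no segment.

Finally, $\sigma$ is strictly concave on $\boldsymbol\eta(\mathcal D)$. So any other maximizer has the same gradient as $\mathsf h$ on $\mathcal L$, and agrees with $\mathsf h$ there because $\overline{\mathcal L}$ touches the boundary of the square. On the rest of each row the slope of $\mathsf h$ is extremal, so the two functions agree everywhere. Since $\sigma$ vanishes at the corners, the maximum is $\mathsf c$. ∎

The next corollary is what makes the limit shape compatible with reducedness.

**Corollary 4.3.** *For each interval of the wall, the form $\omega\,dx+\omega'\,dy$ extends from $\mathcal L$ to a continuous closed form on $\{\mathsf h<1\}\cap(0,1)^2$. It is continuous up to $\Gamma$.*

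*Proof.* On $\mathcal L$ we have $\partial_y\eta=\partial_x\eta'$ and the Euler–Lagrange equation $\partial_xV+\partial_yH=0$. By (2.6), $\partial_y\omega=\partial_x\omega'$.

At the boundaries of the first three contact sets, $\eta$ tends to $1$ or to $0$. In the first case $\omega\le1-\eta\to0$. In the second case the gluing segment shrinks or recedes, and $\omega$ tends to the harmonic measure in an ordinary cylinder. The same holds for $\omega'$. So the form extends continuously by constants. It remains closed, since the interfaces are rectifiable. ∎

## 5. From transfer matrices to reduced pipe dreams

### 5.1. Sorting

Take any six-vertex configuration, and put letters on its incoming pipes. Propagate them by the *sorting rule*: at a cross, the larger letter leaves to the east. A cross is *real* if its west letter is strictly larger than its south letter, and *fake* otherwise.

Let $N_k$ be the function on faces that increases by one when we step right or down across the letter $k$. Put $N_{\ge k}=\sum_{l\ge k}N_l$.

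**Lemma 5.1.**

(a) *For two letterings of one configuration in a rectangle, the maximal difference of their functions $N_{\ge k}$ is attained on the left or bottom side.*

(b) *For $k>l$, the number of real crosses of $k$ and $l$ in a region equals $\oint N_k\,dN_l$, taken counterclockwise along its boundary.*

*Proof.* Depending on the tile, the northeast value of $N_{\ge k}$ is the northwest value, the southeast value, or $\max(\mathrm{NW},\mathrm{SE}-1)$. This gives (a). Part (b) is immediate for a single tile, and both sides are additive. ∎

Summation by parts shows that changing the heights by at most $e$ changes the integral in (b) by $O(e\cdot\text{perimeter})$.

### 5.2. The upper bound

**Lemma 5.2.** *Fix $\varepsilon>0$ and a compact set of slopes in $(0,1)^2$. There are $\kappa,\beta>0$ such that for every $J$ there is $\delta>0$ with the following property.*

*Let $N$ be large and $L=\lfloor\kappa N\rfloor$. Let $\ell_1,\dots,\ell_J$ be affine functions for which $(1,1)-\sum_k\nabla\ell_k=\boldsymbol\eta$ lies in the compact set. Let $\mathcal X$ be the set of configurations of width $N$ and height $L$ that have a lettering with $|N_k-\ell_k|\le\delta N$ for all $k$ and at most $\beta NL$ fake crosses. Then $|\mathcal X|\le e^{NL(\sigma(\boldsymbol\eta)+\varepsilon)}$.*

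*Proof.* By (4.1), choose $H$ with $\lambda(\eta,H)-H\eta'<\sigma(\boldsymbol\eta)+\varepsilon/2$. Finitely many values of $H$ suffice for the compact set.

*Passing to a ring.* Add a margin of width $O(\delta N)$ so that all configurations in $\mathcal X$ have the same doubly periodic boundary. This is possible because the slope is interior. Insert a column of vertical holes after every $r$ columns.

Place the box on a ring, between two *bays* of width $L$. Pipes entering the box from the left start in the left bay. Pipes leaving it on the right stop in the right bay. They do so without crossing if lower rows use positions further to the right. Then $L$ extra rows, each with at most one jump, carry the pipes from the right bay to the adjacent left bay, preserving their order.

Stack $M$ independently chosen elements of $\mathcal X$ in this way. Letter the initial word according to the $\ell_k$, and apply the sorting rule. By Lemma 5.1(a), the heights in each copy are within $C(J,M)\delta N$ of the $\ell_k$, up to additive constants. By Lemma 5.1(b), each copy has at most $2\beta NL$ fake crosses if $\delta$ is small.

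*Removing fake crosses.* At a fake cross, one pipe stops at the position that another pipe leaves. Shorten the jump of the first pipe so that it lands on the last hole it passes, or cancel the jump if it passes none. Perform the remaining part later, once its target has been vacated.

A chain of cancelled jumps lies between two consecutive holes. So $r$ extra rows per original row suffice. Each delayed jump covers exactly one hole. All rows are now allowed, and the new sequence of rows determines the original configurations.

*Counting.* Use $\mathbf B(1)$ for the original rows and $u^{-d}\mathbf B(u)$, with $u>1$, for the extra rows. The extra rows of one copy cover at most $2\beta NL+L^2$ holes. The total displacement of the pipes in one copy is $NL(1-\eta'+O(\kappa+r^{-1}+J\delta/\kappa))$. Lemma 3.1 gives
$$|\mathcal X|\le R(1)^L\,\big(u^{-d}R(u)\big)^{(r+1)L}\,u^{2\beta NL+L^2}\,e^{HNL(1-\eta'+O(\kappa+r^{-1}+J\delta/\kappa))}\,e^{C(J,H)N^2/M}.$$

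Apply Proposition 3.2, and note that $W(u)-H-\eta\log u\to0$ as $u\to\infty$. Choose first $r$, then $u$, then $\kappa$ and $\beta$, and finally $M$ and $\delta$. We obtain $\log|\mathcal X|\le NL(\lambda-H\eta'+\varepsilon/2)$. ∎

For slopes near the boundary of the square, a box has at most $e^{\varepsilon NL}$ configurations. Indeed, a configuration is determined by its boundary and either its vertical or its horizontal edges, and one of these two families is almost constant.

**Proposition 5.3.** *For every closed set $\mathcal K\subset\mathcal H$, the number of reduced bumpless pipe dreams with rescaled height function in $\mathcal K$ is at most*
$$\exp\Big(n^2\Big(\max_{g\in\mathcal K}\iint\sigma(\nabla g)+o(1)\Big)\Big).$$

*Proof.* Fix $\varepsilon$, take $\kappa,\beta$ from Lemma 5.2, and choose $J>1/(\beta\varepsilon)$. Divide the entry columns into $J$ consecutive groups of nearly equal size, lettered in decreasing order from left to right.

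In a reduced configuration, the horizontal pipe at a cross entered to the left of the vertical one. So the fake crosses are exactly those within a group, and there are at most $n^2/J$ of them. Boxes with more than a fraction $\beta$ of fake crosses thus cover at most a fraction $\varepsilon$ of the square.

The rescaled tuples $(N_1,\dots,N_J)$ lie in a compact set. By Rademacher's theorem, any limiting tuple is affine to the precision required by Lemma 5.2 on all but a fraction $\varepsilon$ of the boxes of a sufficiently fine grid. Multiplying the bounds for the boxes, we find that the configurations near this tuple number at most $\exp(n^2(\iint\sigma(\nabla g)+O(\varepsilon)))$, where $g$ is the corresponding height function. A finite cover completes the proof. ∎

### 5.3. The lower bound

Partition the wall into $J$ intervals, numbered from the end $\zeta=-1$. Let $\omega_k,\omega'_k$ be their harmonic measures from $o,o'$.

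**Lemma 5.4.** *For $b\in\mathbb S$ and $\varepsilon>0$, there are an $N\times L$ rectangle and at least $e^{NL(\lambda-H\eta'-\varepsilon)}$ configurations in it with a common doubly periodic lettered boundary. The letter $k$ has densities within $\varepsilon$ of $\omega_k$ on the bottom side and of $\omega'_k$ on the left side. Each configuration has at most $NL(\max_k\omega_k+\varepsilon)$ fake crosses.*

*Proof.* Use the ring with $m$ distinct letters and $\theta=0$. Conjugating $\mathbf B(1)/R(1)$ by $\psi$ gives a Markov chain on words. Restrict it to a recurrent class. Let $\pi_N$ be the stationary distribution of the entry on a horizontal edge, with the letter $i$ identified with $a=i/N$.

By Jensen's inequality, $\pi_N$ is a subgradient of $N^{-1}\log(e^{NH}R(1))$ as a function of the fields. Deform the wall, and adjust $b$ so that $\eta$ is constant and $\dot H$ is prescribed. By Proposition 3.2 and (2.3), the limiting free energy has derivative
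$$\eta'\dot H+\int\dot\theta\,d\omega',\qquad\partial_a\dot\theta=-2\varphi,$$
where $\omega'$ now denotes the whole harmonic measure from $o'$. Both $\dot H$ and $\varphi$ are arbitrary, and the deformation can have either sign. Hence $\pi_N\to\omega'+\eta'\delta_\circ$.

Fix a large $N$ and let $L\to\infty$. With probability bounded below, the chain returns to its initial word after $L$ steps, with empirical frequencies close to $\pi_N$. Each such trajectory has probability $\exp(-NL(\lambda-H\eta'+o(1)))$. Cut the ring, and fix the letters along the cut at the cost of a factor $(N+1)^L$.

Now merge the letters according to the partition of the wall. By Lemma 5.1(b) and periodicity, the crosses inside the $k$th class have density at most $\omega_k\omega'_k+o(1)$. ∎

**Proposition 5.5.** *We have $Z_n\ge\exp(\mathsf cn^2-o(n^2))$.*

*Proof.* Fix $\varepsilon>0$. Choose the partition of the wall so that $\iint_{\mathcal L}\max_k\omega_k<\varepsilon$. By Corollary 4.3, there are functions $g_k$ with $dg_k=\omega_k\,dx+\omega'_k\,dy$. Inside $[\varepsilon,1-\varepsilon]^2$, extend $\mathsf h$ and the $g_k$ slightly beyond $\Gamma$ as $C^1$ functions. Denote the extension of $\mathsf h$ by $\tilde{\mathsf h}$.

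*Step 1. Gluing.* Divide $[\varepsilon,1-\varepsilon]^2$ into square cells of side $\delta$. Let $\Omega$ be the union of the cells that meet $\{\mathsf h<1\}$. It is a Young diagram. Prescribe the height $\lfloor n\tilde{\mathsf h}\rfloor$ on the boundaries of its cells.

Call a cell *nearly frozen* if somewhere in it the slope is within $\varepsilon_1$ of $(1,1)$, $(1,0)$ or $(0,1)$. Fill such cells according to $\lfloor n\tilde{\mathsf h}\rfloor$.

In the other cells the slopes stay in a compact subset of $(0,1)^2$, by Proposition 4.2. Tile each of them with independent blocks from Lemma 5.4, for a state $b$ occurring in that cell. By uniform continuity, the blocks can be joined to the prescribed boundary through a margin of relative width $o(1)$. Here and below, $o(1)$ refers to $n\to\infty$ followed by $\delta\to0$, with the precision in Lemma 5.4 tending to zero with $\delta$.

*Step 2. Few fake crosses.* Letter the pipes entering $\Omega$ so that the increments of $N_k$ follow those of $ng_k$, and apply the sorting rule. We estimate $N_{\ge k}-n\sum_{l\ge k}g_l$ cell by cell.

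A cell filled with blocks adds at most $o(\delta n)$ to the error, by Lemma 5.1(a). A nearly frozen cell adds $O(\varepsilon_1\delta n)$, because both functions are then almost constant along its rows or along its columns. Errors propagate only north and east, through $O(1/\delta)$ cells. So the total error is $(O(\varepsilon_1)+o(1))n$.

By Lemma 5.1(b), the number of real crosses in $\Omega$ is
$$n^2\Big(\iint_\Omega\sum_{k>l}(\omega_l\omega'_k-\omega_k\omega'_l)+O(J^2\varepsilon_1)+o(1)\Big).$$
The same lemma shows that the total density of crosses in a block exceeds this integrand by at most $\max_k\omega_k+o(1)$. In nearly frozen cells, both the density of crosses and the integrand are $O(\varepsilon_1)$. Taking $\varepsilon_1\ll\varepsilon/J^2$, we conclude that there are $O(\varepsilon n^2)$ fake crosses.

*Step 3. Truncation.* Replace the height $h$ on $\Omega$ by $\min(h,n)$, and use $\lfloor n\mathsf h\rfloor$ outside $\Omega$. This gives a bumpless pipe dream $D$. Call a tile *frozen* if all four of its faces have height $n$. Frozen tiles are crosses. The only other effect of the truncation is that some empty tiles become elbows, with frozen tiles to their south and east.

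Keep the frozen crosses and the remaining real crosses in $\Omega$. Resolve the other $O(\varepsilon n^2)$ crosses into pairs of touching elbows. Each pipe now has three parts: a vertical run through frozen tiles, a middle part, and a horizontal run through frozen tiles. If the middle part has any crosses, they all occur in $\Omega$, where the pipe has a single letter.

Two middle parts cannot cross twice, since the larger letter is horizontal at each real cross. At a frozen cross, the initial run of one pipe meets the final run of the other. The first pipe then lies northeast of this cross apart from its initial run, and the second lies southwest of it apart from its final run. So they have no other cross.

The kept crosses therefore form a reduced subword. The length of the Demazure product $w(D)$ is at least the length of any reduced subword. Hence the *excess* $\#\text{crosses}-\ell(w(D))$ is $O(\varepsilon n^2)$.

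*Step 4. Counting.* Varying the blocks in the cells away from $\Gamma$ gives at least $\exp(n^2(\mathsf c-o_\varepsilon(1)))$ different $D$, where $o_\varepsilon(1)\to0$ with $\varepsilon$. A bumpless pipe dream has as many empty tiles as crosses. The two formulas for Grothendieck polynomials in [FK] and [Wei] give
$$\sum_{D\text{ bumpless}}\beta^{\operatorname{excess}(D)}(1+\beta)^{\#\text{NW elbows}}=\sum_{D\text{ classical}}\beta^{\operatorname{excess}(D)},$$
where the second sum is over ordinary pipe dreams of order $n$.

So there are at least as many ordinary pipe dreams as bumpless ones with any given excess $e$. An ordinary pipe dream with excess $e$ becomes reduced after $e$ crosses are deleted. Hence there are at most $\binom{n^2}eZ_n$ of them. Let $\varepsilon\to0$. ∎

*Proof of Theorems 1.1 and 1.2.* Propositions 4.2, 5.3 and 5.5 give $\log Z_n=\mathsf cn^2+o(n^2)$. The functional $\iint\sigma(\nabla g)$ is upper semicontinuous, and $\mathsf h$ is its only maximizer. So Proposition 5.3, applied to $\{g:\|g-\mathsf h\|_\infty\ge\delta\}$, gives part 3 of Theorem 1.2. ∎

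## 6. Permutons of near-maximizers

*Proof of Theorem 1.3.* By Theorem 1.2, there are reduced bumpless pipe dreams $D_n$ with permutations $w_n$ whose rescaled heights converge to $\mathsf h$. We view $\mu$ as the limiting law of the entry column $x$ and the exit row $y$ of a pipe.

Fix $(x_0,y_0)\in\Gamma$ and a small $\varepsilon>0$. Let $S$ be the southeast quadrant at $(x_0+\varepsilon,y_0+\varepsilon)$. Choose $0<\varepsilon'<\varepsilon$ so that $(x_0-\varepsilon',y_0+\varepsilon)$ and $(x_0+\varepsilon,y_0-\varepsilon')$ lie in $E$.

Consider a pipe that visits $S$, starts to the left of $x_0-\varepsilon$, and exits above $y_0-\varepsilon$. Its portion between the column $x_0-\varepsilon'$ and the row $y_0-\varepsilon'$ lies in $E$. All but $o(n^2)$ tiles in $E$ are crosses. So, apart from $o(n)$ exceptional pipes, this portion has $\Delta x+\Delta y-o(n)$ crosses, where $\Delta x\times\Delta y$ is the rectangle it spans.

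By reducedness, these crosses involve distinct pipes. Each of them must also pass through the left or top side of the rectangle. But these two sides carry only
$$\Delta x+\Delta y-2n\big(1-\mathsf h(x_0-\varepsilon',y_0-\varepsilon')\big)+o(n)$$
pipes, and $\mathsf h(x_0-\varepsilon',y_0-\varepsilon')<1$. So there are only $o(n)$ pipes of the kind considered.

Now $(1-y_0-\varepsilon)n-o(n)$ pipes enter $S$ from the left. At most $2\varepsilon n+O(1)$ of them start to the right of $x_0-\varepsilon$. Almost all the others therefore exit below $y_0-\varepsilon$. Letting $\varepsilon\to0$, we get $\mu\{x\le x_0,\ y\ge y_0\}=1-y_0$. Hence $\mu\{x>x_0,\ y>y_0\}=0$, and the first claim follows.

For any point $(x,y)$, exactly $(1-x)n$ pipes enter its southeast quadrant from the bottom, and $(\mathsf h(x,y)-x)n+o(n)$ pipes leave it through the top. So
$$\mu([x,1]\times[y,1])\ge1-\mathsf h(x,y).$$
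Apply this at the northwest corner of the rectangle spanned by a short arc of $\Gamma$. By the first claim, all the mass of the quadrant lies in this rectangle. The right-hand side equals $(\eta+o(1))\Delta x$. Summing over a fine subdivision of $I$ gives $\mu(I)\ge\int_I\eta\,dx$. ∎

## 7. Additional remarks and open problems

### 7.1. The constant

Theorem 1.1 reduces Stanley's constant to the linear problems (1.1) and (1.4). We have not evaluated it numerically, and we do not know a simpler expression.

### 7.2. The rest of the permuton

Theorem 1.3 describes the southeast boundary of every limiting permuton, but not its interior. We expect that a typical pipe keeps a fixed point of the wall and follows a level line of the corresponding closed form in Corollary 4.3. This would determine the permuton completely. We do not prove it here.

### 7.3. Fluctuations and general $\beta$

The density jumps across $\Gamma$, unlike at the arctic circle of the Aztec diamond. What are the fluctuations of this interface? It would also be interesting to find the deformation of (1.1) that connects the Schubert model to the Grothendieck model of [MPPY].
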